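\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dG}{d_{\mathrm{Good}}}
\newcommand{\dF}{d_{\mathrm{fr}}}

\begin{document}

\title{An $h$-principle for horizontal Goodman surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Anosov flow with orientable foliations determines a framing of its $3$-manifold. We show that the number of horizontal Goodman surgeries needed to pass between two such flows, transitive or not, equals the number of Dehn surgeries needed to pass between the two framed manifolds, up to a universal additive constant. In particular, flows with homotopic framings are a uniformly bounded number of surgeries apart. Combined with a theorem of Tsang, the mere finiteness of this number gives the Christy--Fried--Ghys conjecture.
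\end{abstract}

\maketitle

\section{Introduction}

An \textbf{Anosov flow} on a closed $3$-manifold is a nonsingular smooth flow whose normal bundle splits into invariant line bundles $E^s$ and $E^u$, the first uniformly contracted and the second uniformly expanded. In this paper closed $3$-manifolds are connected and oriented, and \emph{$E^s$ and $E^u$ are always assumed to be orientable}.

Goodman \cite{Goo83} and Fried \cite{Fri83} discovered that Dehn surgery along a closed orbit turns one Anosov flow into another. Two flows are \textbf{almost equivalent} if they become orbit equivalent once finitely many closed orbits are removed from each. The central problem about this relation is the following analogue of the Lickorish--Wallace theorem.

\begin{conj}[Christy, Fried, Ghys]\label{conj:cfg}
All transitive Anosov flows with orientable foliations are almost equivalent.
\end{conj}

Tsang \cite{Tsa24a} developed a version of the surgery along more general curves. A curve transverse to both weak foliations has a nonzero slope with respect to $(E^u,E^s)$. Its tangent field is \textbf{steady} if, whenever an orbit runs from one point of the curve to another, the flow carries the first tangent line to a line of smaller absolute slope than the second. One can then cut along a thin annulus that contains the curve and is transverse to the flow, and reglue by any power of a Dehn twist of the appropriate sign. The result is an Anosov flow. This is \textbf{horizontal Goodman surgery}; we count it as one surgery, whatever the power.

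\begin{thm}[{Tsang \cite[Theorem 1.3]{Tsa24a}}]\label{thm:tsang}
A horizontal Goodman surgery on a transitive Anosov flow produces an almost equivalent, hence transitive, flow.
\end{thm}

We ask not only whether two flows are related by such surgeries, but how many are needed. Let $\dG$ be the distance in the graph whose vertices are Anosov flows, up to orbit equivalences preserving the orientation of the manifold, and whose unoriented edges are horizontal Goodman surgeries.

There is a topological lower bound. The flow direction and the bundles $E^u,E^s$ trivialize the tangent bundle, so a flow $\phi$ determines a \textbf{framed manifold} $\tau_\phi$, that is, a $3$-manifold with a homotopy class of trivializations. The cut-and-twist operation makes sense for any framed manifold, with no reference to dynamics. We call it \textbf{framed surgery} (Definition \ref{defn:framed}); it is a $\frac1n$ Dehn surgery compatible with the framing. Let $\dF$ be the resulting distance between framed manifolds, taken up to orientation preserving diffeomorphism. Our main theorem says that this lower bound is essentially exact.

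\begin{thm}\label{thm:main}
There is a universal constant $C$ with the following properties.
\begin{enumerate}
\item For any two Anosov flows $\phi,\psi$ with orientable foliations on closed oriented $3$-manifolds,
\[
\dF(\tau_\phi,\tau_\psi)\le \dG(\phi,\psi)\le \dF(\tau_\phi,\tau_\psi)+C<\infty .
\]
If $\phi$ and $\psi$ are transitive, the upper bound is achieved by a path of transitive flows.
\item Every framed closed $3$-manifold is within distance $2$ of some $\tau_\phi$.
\end{enumerate}
\end{thm}

Thus the surgery graph of Anosov flows is isometric, up to additive error, to the surgery graph of all framed $3$-manifolds. The theorem is already surprising when $\dF=0$.

\begin{cor}\label{cor:same}
Two Anosov flows on the same manifold with homotopic framings are related by at most $C$ horizontal Goodman surgeries. The bound depends neither on the flows nor on the manifold.
\end{cor}

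The qualitative part of the theorem, together with Theorem \ref{thm:tsang}, gives the following.

\begin{cor}\label{cor:cfg}
Conjecture \ref{conj:cfg} holds.
\end{cor}

The construction also confirms \cite[Conjecture 7.2]{Tsa24a}, which predicts that Theorem \ref{thm:tsang} fails without transitivity.

\begin{cor}\label{cor:trans}
Every Anosov flow with orientable foliations can be made transitive by one horizontal Goodman surgery.
\end{cor}

\subsection{Earlier work}
Minakawa proved Conjecture \ref{conj:cfg} for suspensions. Dehornoy and Shannon \cite{DS26} wrote out his argument, bounded the number of orbits needed in terms of the monodromy, and asked for a large-scale description of the graph of surgeries along closed orbits. Tsang proved the conjecture for flows with Penner type Birkhoff sections \cite{Tsa24b} and for flows on graph manifolds \cite{Tsa26}.

The closest result to ours is due to Barthelm\'e, Salmoiraghi and Tsang \cite{BST26}. They connect every Anosov flow with orientable foliations, transitive or not, to a suspension, provided that one also allows a further operation called bicontact padding. We need no further operation, and we control the number of steps. Our method is different and uses neither Birkhoff sections nor mapping class groups.

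Theorem \ref{thm:main} has a counterpart in contact topology: contact and smooth surgery distances differ by a bounded amount \cite{EKO22,KNY25}. There one can pass through flexible, overtwisted structures. Here every intermediate flow must be Anosov.

Our cone argument descends from \cite{HT80,Goo83,Tsa24a} and from the theory of linked twist maps. The steep pairs below are bicontact structures in the sense of \cite{Mit95,ET98}, and our surgery curves are Legendrian-transverse as in \cite{Sal22}. The use of rapidly turning fields is modelled on convex integration \cite{Gro86}.

\subsection{Sketch of proof of Theorem \ref{thm:main}}
\begin{itemize}
\item A flow is Anosov if it has a transverse cone field that opens up fast enough along orbits. Any cone field can be made to do so, if its edges may jump back on many tiny discs.
\item A strong twist along an annulus tangent to one edge of the cone makes jumps of the other edge harmless. We thread all the discs for a given edge onto a \emph{single} annulus. So two surgeries turn a framing into an Anosov flow.
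\item Replacing one edge of the cone field by another costs six horizontal Goodman surgeries. Deforming the vector field inside disjoint small balls that the annuli avoid costs none.
\item Since $SO(3)$ has compact universal cover, any homotopy of framings can be replaced by a bounded number of these moves.
\end{itemize}

\subsection*{Outline of paper}
Section \ref{sec:prelim} sets up framings and cone fields. Section \ref{sec:systems} obtains Anosov flows from systems of annuli, and Section \ref{sec:building} constructs such systems. Section \ref{sec:chains} compares them and proves the results above. Section \ref{sec:questions} lists some questions.

\subsection*{Notational conventions}
\begin{itemize}
\item $X$ is a nonsingular smooth vector field on $M$, with flow $\phi^t$ and oriented normal bundle $\nu=TM/\mathbb RX$. The derivative $d\phi^t$ acts on $\nu$.
\item A \textbf{flow box} is an embedded product $D\times I$ in which $X=\partial_t$. Here $I$ is a compact interval, and $D$ is a closed disc unless we allow it to be an annulus.
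\item A constant is \textbf{universal} if it depends on nothing, in particular not on $M$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Framed surgery}
Up to homotopy, a positively oriented framing of $M$ is the same as a nonsingular vector field $X$ together with a nowhere zero section $Z$ of $\nu$. For an Anosov flow we take $Z$ in $E^u$. Its sign does not affect the homotopy class.

By an \textbf{annulus} we mean a copy $A$ of $\mathbb R/\mathbb Z\times[-1,1]$, with coordinates $(h,k)$, embedded transversely to $X$. We identify $TA$ with $\nu|_A$. The \textbf{circles} of $A$ are the level sets of $k$. A \textbf{twist} is a map
\[
\sigma(h,k)=(h+\rho(k),k),
\]
where $\rho$ is nondecreasing and equal to an integer near each end of $[-1,1]$. Twists of the other handedness are obtained by reversing $h$. To \textbf{twist along $A$} is to cut along $A$ and glue the incoming side to the outgoing side by $\sigma$. Flow collars give the result a smooth structure, and $X$ descends to it.

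\begin{defn}\label{defn:framed}
Suppose that $dk(Z)>0$ along $A$. Since $d\sigma$ preserves $dk$, linear interpolation in a collar turns $Z$ into a nowhere zero section on the twisted manifold. The new framed manifold is obtained by \textbf{framed surgery}.
\end{defn}

The inverse of a framed surgery is again a framed surgery.

\begin{lemma}\label{lem:framed}
\leavevmode
\begin{enumerate}
\item If $\dF(\tau,\tau')=m$, then $\tau'$ is obtained from a representative of $\tau$ by simultaneous framed surgeries along $m$ disjoint annuli.
\item The distance $\dF$ is finite.
\item The framed manifold $\tau_\phi$ depends only on the vertex represented by $\phi$, and $\dF(\tau_\phi,\tau_\psi)\le\dG(\phi,\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the first $m-1$ surgeries are simultaneous and produce a framing $\tau_0$. The last one uses an annulus $A$ and a framing $\tau_1$ joined to $\tau_0$ by a homotopy $\tau_s$. After shrinking and an isotopy, $A$ misses the earlier surgery tori. Let $\chi$ be $0$ near these tori and $1$ near $A$. The framing $x\mapsto\tau_{\chi(x)}(x)$ is homotopic to $\tau_0$ relative to the tori and to $\tau_1$ relative to a neighborhood of $A$. So it serves for all $m$ surgeries.

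(2) A knot with meridian $\mu$ and longitude $\lambda$ is the core of an annulus as in Definition \ref{defn:framed}, after a homotopy of $\tau$, exactly when the frame given by its tangent and $\lambda$ is homotopic to $\tau$ along the knot. This says that the spin structure of $\tau$ extends over a $2$-handle attached along $\lambda\pm\mu$. Every spin $3$-manifold bounds a spin $4$-manifold made of a $0$-handle and $2$-handles \cite{Kap79}. Hence $\tau$ is at finite distance from a framing of $S^3$.

Framings of $S^3$ are classified by the $d_3$-invariant of a plane field transverse to $X$. For a standard Reeb field and a thin annulus around the Legendrian unknot with $tb=-1$, framed surgery is contact $\frac1n$-surgery. For $n=2$ this gives back $S^3$ and changes $d_3$ from $-\frac12$ to $\frac12$, by the formula in \cite{DGS04}. The modification takes place in a ball, so it can be applied to any framing.

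(3) Bowden and Massoni \cite{BM25} show that an orbit equivalence between Anosov flows with orientable foliations is a uniform limit of diffeomorphisms that carry the two weak plane fields arbitrarily close to those of the other flow. This gives the first assertion.

Now consider a horizontal Goodman surgery along $A$. By the cone construction in the proof of \cite[Theorem 4.5]{Tsa24a}, the old and new unstable directions on the cut manifold lie in a common field of convex cones. On both copies of $A$ they are transverse to the circles and point to the same side. The straight line homotopy between them shows that the framing changes by a framed surgery.
\end{proof}

\subsection{Lyapunov forms and steep pairs}
A \textbf{Lyapunov form} is a smooth field $Q$ of nondegenerate indefinite quadratic forms on $\nu$ such that $L_XQ$ is positive definite. We use the standard criterion that a flow on a closed manifold is Anosov if it has a Lyapunov form \cite{Lew80,Woj00}. In that case $Q$ is positive on $E^u$ and negative on $E^s$. Conversely, if the flow is Anosov and $g$ is a metric on $\nu$, then $\int_0^T((\phi^t)^*g-(\phi^{-t})^*g)\,dt$ is a Lyapunov form for large $T$.

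A \textbf{ray field} is a smooth field of rays in $\nu$. A \textbf{pair} $P=(\eta^-,\eta^+)$ consists of two ray fields that form a positive basis. Its \textbf{cone} is the open convex cone between them. A section of the cone determines a framing.

Fix a metric on $\nu$. Let $a^+$ be the counterclockwise angular speed of $\eta^+$ along orbits, relative to $d\phi^t$. Let $a^-$ be the clockwise speed of $\eta^-$, and let $b$ be the rate at which $d\phi^t$ expands area.

\begin{defn}
The field $\eta^\pm$ is \textbf{steep} at a point if $a^\pm>|b|/2$ there. A pair is steep if both its fields are.
\end{defn}

Steepness is unaffected by time changes. Every ray field will carry a sign, and when discussing a negative field alone we measure angles clockwise. In terms of an angle function $\theta$, steepness then reads
\begin{equation}\label{eq:steep}
X\theta>\Psi(x,\theta)
\end{equation}
for a continuous function $\Psi$.

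Let $Y^\pm$ be the unit vectors in $\eta^\pm$, let $\gamma$ be the angle between them, and put $\alpha^+(v)=v\wedge Y^+$ and $\alpha^-(v)=Y^-\wedge v$. The form $Q_P=\alpha^+\alpha^-/\sin\gamma$ is homogeneous of degree zero in each $Y^\pm$ and of degree one in the area form. Differentiating gives
\begin{equation}\label{eq:LQ}
L_XQ_P=\frac{a^+(\alpha^-)^2+a^-(\alpha^+)^2}{\sin^2\gamma}+\frac{b\,\alpha^+\alpha^-}{\sin\gamma}.
\end{equation}
So $Q_P$ is a Lyapunov form wherever $P$ is steep.

Conversely, let $Q=\alpha^+\alpha^-$ be a Lyapunov form. Rescale the two factors inversely so that their squares have equal coefficients in $L_XQ$, and declare them orthonormal. By \eqref{eq:LQ}, the null pair of $Q$ is then steep and orthogonal. In particular, every Anosov flow has a steep orthogonal pair for some metric, and this pair represents $\tau_\phi$.

A curve is \textbf{Legendrian} for $\eta$ if its velocity projects to a nonzero vector in $\eta$. If $\eta$ is steep, then near an embedded Legendrian curve there are \textbf{normal coordinates} $(q,y,p)$: the functions $q,y$ are constant along orbits, $\eta$ is spanned by $\partial_q+p\partial_y$, and the curve is $y=p=0$. To get them, choose $(q,y)$ on a transverse surface containing the curve and let $p$ be the slope of $\eta$. Steepness gives $Xp\ne0$. In these coordinates, Legendrian curves are the $1$-jets of functions $y(q)$.

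\section{Systems of annuli}\label{sec:systems}

\subsection{Twisting along one annulus}
Let $P$ be a steep pair near an annulus $A$. We say that $A$ is \textbf{adapted} to one of the two fields if $\partial_h$ lies in that field and $dk$ is positive on the other. We allow the other field to \textbf{jump} across a compact subset of the interior of $A$. This means that it is smooth elsewhere, and that it is smooth and steep up to each side.

A twist is \textbf{$\epsilon$-sharp} if there is an interval $J\subset(-1,1)$ such that the jump lies in $\{k\in J\}$, $\rho'\ge1/\epsilon$ on $J$, and $\rho$ varies by at most $\epsilon$ on each component of $[-1,1]\setminus J$.

\begin{lemma}\label{lem:twist}
Let $A$ be adapted, and fix a neighborhood of it. If $\epsilon$ is small, then after any $\epsilon$-sharp twist $Q_P$ can be modified in that neighborhood to a smooth Lyapunov form. Its null pair represents the framing given by framed surgery. The bound on $\epsilon$ is uniform over compact families of the data.
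\end{lemma}

\begin{proof}
On either side of $A$ we have $Q_P=dk\,(\beta\,dh+\beta'\,dk)$ with $\beta>0$. Put $\Delta=\sigma^*Q_{\mathrm{out}}-Q_{\mathrm{in}}$. For a vector $v=(v_h,v_k)$ at $x\in A$,
\[
\Delta(v)=\beta_{\mathrm{out}}(\sigma x)\,\rho'\,v_k^2+c_1v_hv_k+c_2v_k^2,
\]
where $c_1,c_2$ are bounded independently of $\sigma$. Over $J$ the first coefficient is at least a constant times $1/\epsilon$. Outside $J$ it is nonnegative, there is no jump, and $\sigma$ moves points by at most $\epsilon$, so $c_1,c_2$ tend to $0$ with $\epsilon$. In both cases $\Delta(v)\ge-o(1)|v|^2$ as $\epsilon\to0$.

In a fixed incoming collar $A\times[-t_0,0]$, regard $Q_P$ as a family of forms $Q_t$ on $TA$, with $\partial_tQ_t$ positive definite. Choose a nondecreasing function $\chi(t)$ equal to $0$ near $-t_0$ and $1$ near $0$, and set $Q'_t=Q_t+\chi(t)\Delta$. For small $\epsilon$, the derivative $\partial_tQ'_t$ is positive definite. Therefore $Q_{-t_0}\le Q'_t\le\sigma^*Q_{\mathrm{out}}$. So $Q'_t$ takes both signs and is nondegenerate.

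The form $Q'$ matches $Q_{\mathrm{out}}$ across the gluing, and it equals $Q_P$ near the lateral boundary of the collar. Rounding the corner at $t=0$ keeps the $t$-derivative positive definite. Finally, the cones of $Q'_t$ are nested, and at the gluing they lie in $\{dk>0\}$. This identifies the framing.
\end{proof}

\begin{lemma}\label{lem:goodman}
Suppose in addition that there is no jump and that $Q_P$ agrees near $A$ with a Lyapunov form on all of $M$. For $\epsilon$ as in Lemma \ref{lem:twist}, the twisted flow is obtained from $\phi$ by a horizontal Goodman surgery, up to orbit equivalence.
\end{lemma}

\begin{proof}
The flow carries null vectors into the positive cone, which contains $E^u$ and misses $E^s$. So both null line fields are steady, and their slopes have opposite signs. Thus $A$, with its circles and the arcs tangent to the other null field, is a surgery annulus in the sense of \cite[Definition 4.1]{Tsa24a}. The twist pushes the positive cone into itself, which is the sign required there.

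By concentrating $\rho$ and interpolating linearly, we can deform $\sigma$ through $\epsilon$-sharp twists until it is as sharp as we like and has the form in \cite[Definition 4.3]{Tsa24a}. We can then deform the coordinate $h$ until the arcs $h=\text{const}$ are null. By Lemma \ref{lem:twist}, all the flows met on the way are Anosov. They are orbit equivalent by structural stability.
\end{proof}

\subsection{Systems}
\begin{defn}
A \textbf{system} on $(M,X)$ consists of a steep pair $(\theta^-,\theta^+)$ and finitely many disjoint annuli, each adapted to one of the two fields. The field $\theta^\pm$ may jump across annuli adapted to $\theta^\mp$, and is smooth elsewhere.
\end{defn}

Fix functions $\rho_n$ with total variation $n$ that give $\epsilon_n$-sharp twists, where $\epsilon_n\to0$ and the intervals $J$ exhaust $(-1,1)$. The \textbf{flow of a system} is obtained by twisting along all its annuli using $\rho_n$. We will only consider finitely many compact families of systems at a time, and $n$ is always chosen last and large. By Lemmas \ref{lem:twist} and \ref{lem:goodman}:
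\begin{itemize}
\item The flow of a system is Anosov with orientable foliations. It depends on $X$ and the annuli, but not on the pair.
\item Adding an adapted annulus that carries no jump changes the flow by one horizontal Goodman surgery.
\end{itemize}

\begin{lemma}\label{lem:transitive}
Suppose that a system has one or two annuli, and that every forward and backward half-orbit of $X$ crosses the interior of each. Then its flow is transitive for large $n$.
\end{lemma}

\begin{proof}
Otherwise the flow has an attractor $\Lambda$ and a disjoint repeller $\Lambda^*$, which are unions of weak unstable and weak stable leaves respectively. Each meets an annulus, since an orbit that misses the annuli is an orbit of $X$.

At the start of the incoming collar of an annulus, the unstable direction lies in the cone of the pair. So on the incoming side it lies in a compact set of directions that is transverse to the circles and independent of $n$. Hence unstable leaves meet the incoming side in graphs $h=g(k)$ over $[-1,1]$, with $|g'|$ bounded independently of $n$. The same holds for stable leaves on the outgoing side. On the outgoing side, unstable leaves are therefore graphs of $g+\rho_n$. These become dense as $n\to\infty$, and each meets every stable graph once $n$ is large.

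If there are two annuli, a generic orbit of $X$ passes directly from each to the other at some time, and so do nearby orbits. By density, $\Lambda$ meets both annuli. In either case, then, $\Lambda$ meets an annulus that $\Lambda^*$ meets, and so $\Lambda\cap\Lambda^*\neq\emptyset$. This is a contradiction.
\end{proof}

\section{Building systems}\label{sec:building}

\subsection{Routes}
Choose an auxiliary Riemannian metric with $|X|=1$, and represent a ray field $\eta$ by a unit vector field $Y\perp X$. A \textbf{route} is a finite concatenation of forward orbit segments of $X$, $-X$ and $Y$. We say that $\eta$ is \textbf{controllable} on an open set $\Omega$ if any point of $\Omega$ can be joined to any other by a route in $\Omega$.

\begin{defn}
A ray field is \textbf{$m$-ample} on $\Omega$ if every maximal orbit segment of $X$ in $\Omega$ has a subsegment along which the field makes at least $m$ full turns, in either direction, relative to $d\phi^t$. It is \textbf{nearly Anosov} if $X$ is Anosov and, outside the interiors of finitely many disjoint flow boxes, the field lies in one fixed open quadrant between $E^s$ and $E^u$.
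\end{defn}

Rotating an $m$-ample field by a function with values in $(-\pi,\pi)$ gives an $(m-1)$-ample field. In particular, if one field of a pair is $m$-ample, then the other is $(m-1)$-ample.

\begin{lemma}\label{lem:control}
A field that is $1$-ample on a connected open set is controllable on it. A nearly Anosov field is controllable on $M$.
\end{lemma}

\begin{proof}
For $x\in\Omega$, transport $\eta$ to $\nu_x$ from all points of the orbit segment of $x$ in $\Omega$. Let $\mathcal C_x$ be the set of positive combinations of two independent vectors obtained in this way. These sets form an open subset $\mathcal C$ of $\nu$.

We claim that the endpoints of a piecewise smooth path whose velocity projects into $\mathcal C$ are joined by a route. Near a point $x$ of the path, the two vectors extend to pullbacks $Y_1,Y_2$ of $Y$ under the flow, and forward segments of $Y_1,Y_2$ are realized by routes. Flowing from $x$ along $Y_1$, $Y_2$ and $X$ for times $s_1,s_2,s_3$ defines a chart in which the path sets off into $\{s_1,s_2>0\}$. So $x$ is joined to slightly later points of the path. In the same way, slightly earlier points are joined to $x$. The claim follows by connectedness of the parameter interval.

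If $\eta$ is $1$-ample, then $\mathcal C_x=\nu_x\setminus\{0\}$, and we are done. If $\eta$ is nearly Anosov, every orbit is outside the boxes at arbitrarily early and late times. The rays transported from these times converge to the two sides of the quadrant, so $\mathcal C$ contains the quadrant.

As in \cite{Hoz24}, we find a volume preserving vector field in this quadrant. Let $e^s,e^u$ span its sides, and choose a smooth $1$-form $\alpha$ that vanishes on $X$ and is positive on both. Put $\beta=\int_{-T}^T(\phi^t)^*\alpha\,dt$. For large $T$, the form
\[
\iota_Xd\beta=(\phi^T)^*\alpha-(\phi^{-T})^*\alpha
\]
is positive on $e^u$ and negative on $e^s$. The vector field $R$ defined by $\iota_R\mathrm{vol}=d\beta$ preserves volume, is transverse to $X$, and lies in the kernel of $\iota_Xd\beta$. So one of $\pm R$ projects into the quadrant. By Poincar\'e recurrence and openness, every point lies on a closed path with velocity in the quadrant. Hence the set reachable from a given point by such paths is both open and closed.
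\end{proof}

\begin{lemma}\label{lem:spin}
Let $O$ be a finite union of disjoint flow boxes over discs or annuli, possibly empty. Fix a metric on $\nu$ and a compact family of ray fields. There is a function $\omega\colon M\to[0,12\pi]$, supported in finitely many disjoint flow boxes in $M\setminus O$, such that for each $\eta$ in the family:
\begin{enumerate}
\item the rotation of $\eta$ by $\omega$ is $5$-ample on $M\setminus O$;
\item if $\eta$ is $5$-ample on $M$, then its rotation by $s\omega$ is $4$-ample on $M$ for all $s\in[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some compact subset of $M\setminus O$ meets every maximal orbit segment of $M\setminus O$. So there are finitely many disjoint transverse discs in $M\setminus O$ that together meet all these segments. Enlarge the discs slightly and thicken them to flow boxes, so thin that the fields of the family barely turn across them. Let $\omega$ be supported in these boxes and equal to $12\pi$ on the original discs. This gives (1). For (2), move the endpoints of a subsegment with five turns out of the boxes. This loses less than one turn, and the turning between the new endpoints is independent of $s$.
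\end{proof}

\subsection{Gates}
We next make a field steep, at the price of jumps inside tiny, well separated boxes.

\begin{lemma}\label{lem:gates}
Let $\eta$ be a ray field on an open set $U$, steep outside the interior of a compact set $W\subset U$. Let $\epsilon,K>0$. For all small $r$ there are finitely many flow boxes in $W$, called \textbf{gates}, of diameter at most $r$ and at mutual distance at least $Kr$, and a smooth steep field $\theta$ on their complement in $U$. The field $\theta$ is $\epsilon$-close to $\eta$ and equal to $\eta$ outside $W$. Each gate $D\times I$ has a compact \textbf{shadow} $S\subset\operatorname{int}D$ with the following property.
\begin{itemize}
\item[$(*)$] Suppose that finitely many disjoint surfaces inside the gate are graphs over open subsets of $D$ that cover $S$. Then $\theta$ extends over the gate as a steep field, $\epsilon$-close to $\eta$, that jumps only across compact subsets of these surfaces.
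\end{itemize}
One can treat finitely many metrics on $\nu$ at once, and finitely many fields at once with all their gates $Kr$ apart. The gates can be made to miss finitely many compact curves transverse to $X$. Every orbit through a prescribed compact subset of $\operatorname{int}W$ can be made to cross a gate over its shadow within time $1$.
\end{lemma}

\begin{proof}
Choose $f\ge0$ supported in $\operatorname{int}W$, positive on the prescribed set, and so large that $X\eta+f>\Psi(\cdot,\eta)$ for each metric. After decreasing $\epsilon$, every field $\eta+u$ with $|u|<\epsilon$ and $Xu=f$ is steep, by \eqref{eq:steep}.

Take $\ell<1$ with $2\ell\max f<\epsilon$. Write $f$ as a finite sum of nonnegative functions, each supported inside a flow box $D'\times[0,\ell]$ contained in $W$. Subdivide each summand further, using a partition of unity on $D'$ of bounded multiplicity whose supports are discs of radius a small fixed multiple of $r$. We obtain $f=\sum f_i$. For a height $t_i\in(\ell/3,2\ell/3)$, define $u_i$ on the corresponding box by
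\[
u_i(z,t)=\int_0^tf_i(z,s)\,ds\quad(t<t_i),\qquad u_i(z,t)=-\int_t^\ell f_i(z,s)\,ds\quad(t>t_i),
\]
and by zero elsewhere. Put $u=\sum u_i$ and $\theta=\eta+u$. Then $Xu=f$ off the jumps, and $|u(x)|\le\int_{-\ell}^\ell f(\phi^tx)\,dt<\epsilon$. The $i$-th gate is a small flow box around the jump of $u_i$, and its shadow is the projection of the support of $f_i$.

Choose the heights one at a time. The tube containing the support of $f_i$ passes near each of the fixed flow boxes a bounded number of times. So only $O(K^2)$ other gates can come within $Kr$ of it, whatever their heights. Each of these excludes a set of heights of measure $O(Kr)$, and each curve to be avoided excludes a set of measure $O(r)$. For small $r$, some height remains.

For $(*)$, split $f_i$ once more by a partition of unity on $S$ subordinate to the given cover, and put the jump of each piece on the corresponding graph. This changes $u$ only inside the gate, and the bound on $|u|$ still holds.
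\end{proof}

\begin{lemma}\label{lem:dodge}
Let $\eta$ be controllable on $\Omega$ and steep on a nonempty open set $G\subset\Omega$. Let $W\subset\Omega\setminus G$ be compact. There are $\epsilon,K,r_0>0$ with the following property. Remove from $\Omega$ finitely many flow boxes in $W$, of diameter at most $r<r_0$ and at mutual distance at least $Kr$. On the remaining open set, every smooth field that is $\epsilon$-close to $\eta$ and equal to $\eta$ outside $W$ is controllable.
\end{lemma}

\begin{proof}
Call the new field $\theta$. Steepness makes the set $\mathcal C$ of Lemma \ref{lem:control}, taken for the open set $G$, nonempty. So there are nonempty open sets $V_1,V_2\subset G$ such that each point of $V_1$ is joined to each point of $V_2$ by a route in $G$. It suffices to join every point to $V_1$, and $V_2$ to every point. The two problems are symmetric.

Let $W'$ be a compact neighborhood of $W$ in $\Omega$. A point outside $W'$ can follow an $\eta$-route to $V_1$ until it first meets $W'$. So we may start in $W'$. By compactness, there are finitely many itineraries, that is, lists of fields and durations, such that each point of $W'$ is taken into $V_1$ by one of them. These $\eta$-routes stay a definite distance from $M\setminus\Omega$ and end a definite distance inside $V_1$.

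Follow the itinerary using $\theta$, with two kinds of detour. Mark a point in each removed box.
\begin{itemize}
\item If a leg begins within $20r$ of a marked point, first move out to that distance along $X$ or $-X$. One of the two directions misses the box.
\item Suppose that during a leg we reach distance $10r$ from a marked point, on a course passing within $2r$ of it. Then move for time $5r$ along the other field: along $\theta$ if the leg follows $\pm X$, and along $X$ otherwise.
\end{itemize}
For small $r$ and $\epsilon$, the two fields are nearly constant and orthonormal at this scale. So the detours and the resumed course miss the box.

Within a leg, successive detours are separated by time at least $Kr/2$ when $K$ is large. Their total duration is therefore $O(1/K+r)$. By Gronwall's inequality, applied to the fixed smooth fields $X$ and $Y$, the new route stays within $O(\epsilon+1/K+r)$ of the old one. Hence it stays in $\Omega$ and ends in $V_1$.
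\end{proof}

\subsection{Necklaces}
A \textbf{necklace} for a steep field consists of an embedded closed Legendrian curve, called its \textbf{string}, normal coordinates along it, and a smooth function $w(q)\ge0$. We identify it with the set
\[
\{(q,\,kw(q),\,kw'(q)):|k|\le1\},
\]
which must lie in the coordinate domain. The parts where $w>0$ and $|k|<1$ are its \textbf{beads}. For small $\kappa>0$, the set
\begin{equation}\label{eq:ribbon}
\{(q,\,k(w(q)+\kappa),\,kw'(q)):|k|\le1\}
\end{equation}
is an embedded transverse annulus with Legendrian circles. It is adapted for the right sign of $k$, and it converges to the necklace as $\kappa\to0$.

A \textbf{layer} of a gate $D\times I$ is a box $D\times I'$ with $I'\subset\operatorname{int}I$. In the next lemma the gates belong to one field and the necklace to another.

\begin{lemma}\label{lem:necklace}
Let $\theta$ be steep and controllable on $\Omega$. Consider finitely many disjoint gates outside $\Omega$. Suppose that each has a neighborhood, contained in the union of $\Omega$ and that gate, on which $\theta$ is smooth and steep. Choose a layer in each gate, and finitely many compact curves missing the layers. Then $\theta$ has a necklace that misses these curves and lies in the union of $\Omega$ and the layers. Its beads lie inside the layers, and their projections cover the shadows.
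\end{lemma}

\begin{proof}
Consider one layer, and enlarge $D$ slightly. On each level $t=\text{const}$, the field $\theta$ defines a nonsingular foliation of the disc. By the Poincar\'e--Bendixson theorem, its leaves exit $D$ in both directions. So on a given level there are finitely many foliated rectangles, with both ends outside $D$, that have subrectangles in $\operatorname{int}D$ whose interiors cover the shadow. This persists for nearby levels, so we may put the rectangles on distinct levels.

Near one rectangle, take normal coordinates in which its level is $p=0$. For $0<s\ll\delta\ll1$, consider the three families of Legendrian arcs
\[
y=y_0+p_0q,\quad p=p_0,\qquad p_0\in\{-\delta,0,\delta\},
\]
that run from one end of the rectangle to the other. Here $y_0\in s\mathbb Z$ for $p_0=0,\delta$, and $y_0\in s\mathbb Z+s/2$ for $p_0=-\delta$. On each arc that passes over the subrectangle, put a bead with $w=\frac9{20}s\,\chi(q)$. The bump function $\chi\le1$ equals $1$ along the subrectangle and vanishes slightly beyond it. All these arcs and beads are disjoint.

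The beads cover the subrectangle. Indeed, at an uncovered point, the numbers $y+\delta q$, $y$ and $y-\delta q$ would be within $s/20$ of $0$, $s/2$ and $s/2$ modulo $s$. This is incompatible with $(y+\delta q)-2y+(y-\delta q)=0$.

The ends of all the arcs lie in $\Omega$, and it remains to join them cyclically. Any $x\in\Omega$ is joined to any $x'\in\Omega$ by a Legendrian arc in $\Omega$. To see this, note that in normal coordinates, $1$-jets of functions join $x$ to every point of some nonempty open set $V$. Take a route from a point of $V$ to $x'$. Replace $\pm X$ by $\pm X+\lambda Y$ with $\lambda>0$ small, keeping the endpoint $x'$ fixed. The new path is piecewise Legendrian and still starts in $V$.

By perturbing the local functions $y(q)$, we can round all corners and put the connecting arcs in general position. The resulting closed curve is embedded and misses the given curves. Finally, extend the normal coordinates from the beads along the connecting arcs.
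\end{proof}

Suppose that both fields of a pair have been modified by Lemma \ref{lem:gates}, and that each has a necklace through the gates of the other and missing its own. If the necklaces are disjoint, then \eqref{eq:ribbon} and $(*)$ produce a system with two annuli. From now on we treat necklaces as annuli, with the understanding that $\kappa$ is chosen small just before $n$ is chosen.

\section{Chains of pairs}\label{sec:chains}

\subsection{Moves}
We consider the following moves on the data $(M,X,P)$ together with a metric on $\nu$.
\begin{itemize}
\item A \textbf{pivot} replaces one field of $P$ and changes nothing else.
\item A \textbf{change of metric} replaces the metric on $\nu$ and may rescale $X$. Here we set $O=\emptyset$.
\item A \textbf{deformation} is a smooth path $(X_s,P_s)$, with the metrics induced by one Riemannian metric on $M$. It is constant outside a compact subset of the interior of a finite disjoint union $O$ of flow boxes of $X_0$. Each $P_s$ must be steep on $O$, and no half-orbit of $X_s$ may stay in $O$.
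\item A \textbf{surgery} uses a disjoint union $O$ of flow boxes over annuli, on which $P$ is steep, each containing an adapted annulus in its interior. It twists along these annuli and replaces $P$ inside $O$ by the null pair given by Lemma \ref{lem:twist}. The new metric is any one for which the new pair is steep on the image of $O$.
\end{itemize}
The last three moves are called \textbf{transitions}. In each of them $M\setminus O$ is connected, and $X$ and $P$ are unchanged there, up to a time change.

\begin{defn}
A \textbf{chain} is a finite sequence of moves with the following properties. At each transition, both fields are $3$-ample on $M\setminus O$. At each pivot, either all three fields involved are $3$-ample on $M$, or all three are nearly Anosov, with the same boxes and with the old and new fields in the same quadrant.
\end{defn}

\subsection{Realizing a chain by surgeries}

\begin{prop}\label{prop:realize}
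Suppose that a chain of $L$ moves begins and ends at Anosov flows $\phi$ and $\psi$ with steep pairs, and that its surgery moves use $m$ annuli in total. Then $\dG(\phi,\psi)\le C_0(L+1)+m$, where $C_0$ is universal. If $\phi$ and $\psi$ are transitive, this bound is achieved by a path of transitive flows.
\end{prop}

\begin{proof}
\emph{Step 1: Preparing the chain.}
Split each pivot in two by passing through a field slightly beyond both the old and the new field. Now every pivot turns its field through a nowhere zero angle. A trivial pivot becomes a small turn followed by its reversal. Insert ten such trivial pivots, of alternating signs, at both ends of the chain and on both sides of each transition. The number of moves is $O(L+1)$.

We regard each pivot as creating a new field, which keeps its identity across transitions until it is replaced. The \textbf{window} of a pivot $e$ consists of its three fields together with the field created by the next pivot, if there is one. If $e$ is followed by a transition, let $O_e$ be the corresponding set $O$; otherwise let $O_e=\emptyset$. Because of the inserted pivots, all fields in the window of $e$ are steep on $O_e$.

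For each $e$, choose a small open ball $G_e$. We take these balls to have disjoint closures, and $\overline{G_e}$ to miss any set $O$ on which a field of its window is required to be steep. There is at most one such $O$. By a $C^0$-small perturbation near $G_e$, and after shrinking $G_e$, make all fields of the window steep on $\overline{G_e}$ for all metrics with which they are used. The four fields at the ends of the chain are already steep and are left alone.

Splitting and perturbing each lose at most one turn of ampleness, and they preserve the nearly Anosov condition. By Lemma \ref{lem:control}, the two fields present after $e$ are controllable on $M\setminus O_e$.

\emph{Step 2: Choosing the gates.}
Apply Lemma \ref{lem:gates} to every field except the four at the ends, which have no gates. For a given field, let $W$ be the complement of a small neighborhood of the sets $O_e$ and $\overline{G_e}$ for the windows containing it. We make it steep for all metrics with which it is used, and we keep all gates in a common window $Kr$ apart. Every half-orbit repeatedly leaves that neighborhood. So we can arrange that, for each of these fields, every half-orbit crosses one of its gates over the shadow.

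Choose $\epsilon$ so small that all pairs remain pairs and all pivots still turn through nowhere zero angles. Let $\Omega_e$ be the complement of $O_e$ and of all gates in the window of $e$. By Lemma \ref{lem:dodge}, we can choose $\epsilon,K,r$ so that, for every $e$, the two modified fields present after $e$ are controllable on $\Omega_e$.

We now construct inductively, after each pivot $e$, a system with two annuli. Each is a necklace for one of the current fields, with beads in layers of the gates of the other, and each lies in the union of $\Omega_e$ and its layers. When a field has no gates, we omit the necklace that would pass through them. Thus the initial and final systems have no annuli, and their flows are $\phi$ and $\psi$.

\emph{Step 3: Crossing a pivot.}
Suppose that $e$ replaces $\theta^+$ by $\hat\theta^+$ and keeps $\theta^-$; the other sign is symmetric. Let $A^\pm$ be the current necklaces for $\theta^\pm$. By induction, they meet the gates of these three fields only in their own layers.

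Lemma \ref{lem:necklace} gives a necklace $\hat A^-$ for $\theta^-$ through the gates of $\hat\theta^+$, and a necklace $\hat A^+$ for $\hat\theta^+$ through the gates of $\theta^-$. We take all four necklaces to be disjoint. In each gate of $\theta^-$, we put the layer of $\hat A^+$ later along the flow than that of $A^+$ if $\hat\theta^+>\theta^+$, and earlier otherwise.

We need a positive field to which both $A^+$ and $\hat A^+$ are adapted. Near a gate of $\theta^-$, let $t_*$ be a height between the two layers. If $\hat\theta^+>\theta^+$, consider
\[
\min\bigl(\hat\theta^+,\ \max(\theta^+,\ \theta^++\Lambda(t-t_*))\bigr).
\]
In the other case, exchange the roles of $\theta^+$ and $\hat\theta^+$. For large $\Lambda$ this field is steep, and it agrees with the appropriate field near each layer. Its corners can be rounded, because \eqref{eq:steep} is an open condition that is convex in the derivative.

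Extend this to a field lying between $\theta^+$ and $\hat\theta^+$, equal to $\hat\theta^+$ near $\hat A^+$, and equal to $\theta^+$ near $A^+$, near $O_e$ and near the remaining gates of the window. The extension is steep outside a compact subset of $\Omega_e\setminus(A^+\cup\hat A^+)$. Apply Lemma \ref{lem:gates} there to get a steep field $\check\theta^+$ that still forms a pair with $\theta^-$. Its gates are those of $\theta^+$ together with some new ones.

We choose the new gates to miss the strings of $A^-$ and $\hat A^-$. By Lemma \ref{lem:dodge}, we can also keep $\theta^-$ controllable on their complement in $\Omega_e$. So $\theta^-$ has a necklace $T^-$ through the new gates, disjoint from the other four.

Starting from $\{A^+,A^-\}$, perform the six operations in the table below. Each row names a pair that makes a system with the annuli present both before and after the operation. Its jumps are placed by $(*)$, and none lies on the annulus being added or removed.
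\[
\begin{array}{l|c|c|c}
\text{operation}&\text{positive field}&\text{it jumps on}&\theta^-\text{ jumps on}\\\hline
\text{add }T^-&\theta^+&A^-&A^+\\
\text{add }\hat A^-&\theta^+&A^-&A^+\\
\text{add }\hat A^+&\check\theta^+&A^-,\,T^-&A^+\\
\text{remove }A^+&\check\theta^+&A^-,\,T^-&\hat A^+\\
\text{remove }A^-&\hat\theta^+&\hat A^-&\hat A^+\\
\text{remove }T^-&\hat\theta^+&\hat A^-&\hat A^+
\end{array}
\]
Moving the jumps of $\theta^-$ from $A^+$ to $\hat A^+$ changes $\theta^-$ only inside its own gates, which $A^-$, $\hat A^-$ and $T^-$ avoid. Since the flow of a system does not depend on the pair, each row is one horizontal Goodman surgery or the inverse of one. We end with the required system $\{\hat A^+,\hat A^-\}$.

\emph{Step 4: Crossing a transition.}
The current annuli miss $O$, and Step 2 did not alter the pair on $O$. A change of metric does not change the flow of the system, up to orbit equivalence. A deformation gives a path of systems with fixed annuli, hence a path of Anosov flows, and these are orbit equivalent. A surgery move changes the flow by one horizontal Goodman surgery for each of its annuli, by Lemma \ref{lem:goodman}. This lemma applies because the sharpness needed depends only on the pair and the metric on $O$. In every case we obtain a system for the new data with the same necklaces.

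This proves the bound. By Step 2 and Lemma \ref{lem:transitive}, every system between two moves has a transitive flow, unless it has no annuli and its flow is $\phi$ or $\psi$. Every other flow on our path is obtained from one of these by horizontal Goodman surgeries in the forward direction. The last assertion follows from Theorem \ref{thm:tsang}.
\end{proof}

\subsection{Chains of bounded length}
The next lemma is an elementary case of the principle that homotopies into compact simply connected manifolds can be given bounded width; compare \cite{NR13}.

\begin{lemma}\label{lem:width}
For each $\delta>0$ there is $N(\delta)$ with the following property. Any two homotopic orthonormal framings of a closed Riemannian $3$-manifold are joined by at most $N(\delta)$ steps of the form $\tau\mapsto\tau\exp(v)$, where $v\colon M\to\mathfrak{so}(3)$ is smooth and $|v|\le\delta$.
\end{lemma}

\begin{proof}
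The difference of the framings lifts to a map $g\colon M\to S^3$ of degree zero. After a small perturbation, $1$ and $-1$ are regular values. Choose a ball $B$ that contains $g^{-1}(-1)$ in its interior and misses $g^{-1}(1)$. The map $\partial B\to S^3\setminus\{\pm1\}\simeq S^2$ has degree zero, so it extends over $B$. This gives a map $g'$ that misses $-1$ and equals $g$ outside $B$.

On $B$, both maps lie in the exponential chart at $-1$, where the linear homotopy between them has tracks of length at most $2\pi$. Then $g'$ contracts radially to $1$ along tracks of length at most $\pi$. Subdivide these homotopies and smooth the intermediate maps.
\end{proof}

\begin{prop}\label{prop:short}
Let $(X,P)$ and $(X',P')$ represent homotopic framings of $M$, with arbitrary metrics on their normal bundles. If both negative fields are $5$-ample on $M$, then the two are joined by a chain of universally bounded length without surgery moves.
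\end{prop}

\begin{proof}
Fix a Riemannian metric on $M$. By a change of metric and a pivot of the positive field at each end, we may assume that both pairs come from orthonormal framings. Here a framing $(X,Y,Z)$ gives the pair spanned by $Y$ and $Z$.

\emph{Fragmenting the homotopy.} Consider one step $\tau\mapsto\tau\exp(v)$ of Lemma \ref{lem:width}, with $\delta$ to be chosen. For small $r$, take a maximal $r$-separated set in $M$. Color it with a universal number $N_0$ of colors, so that points of the same color are at least $30r$ apart. Let $\chi_i$ equal $1$ on the $r$-balls around the points of color $i$, with support in the $2r$-balls and $|d\chi_i|\le2/r$. Put $f_j=1-\prod_{i\le j}(1-\chi_i)$, so that $f_0=0$ and $f_{N_0}=1$. The path
\[
\tau\exp\bigl(((1-s)f_{j-1}+sf_j)\,v\bigr),\qquad s\in[0,1],
\]
is constant outside the $2r$-balls of color $j$. Its covariant derivative is at most $C_1\delta/r+O(1)$, where $C_1$ is universal and the last term is independent of $r$.

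If $\delta$ is universally small and $r$ is small, each of these $2r$-balls lies inside a flow box for the initial vector field, contained in the concentric $10r$-ball. Let $O$ be the union of these boxes. On one such box, let $z$ be the linear function in geodesic coordinates dual to the flow direction at the center. Then $X_sz\ge\frac12$ along the whole path. Define
\[
\zeta=\frac{z+20r}{100r}
\]
on $O$, and extend it to a function $\zeta\colon M\to[\frac1{10},\frac3{10}]$.

\emph{Open} each pair of the path by turning both its fields outward through the angle $\zeta$. On $O$, this adds at least $1/(200r)$ to $a^+$ and $a^-$. All other contributions to $a^\pm$ and $b$ are at most a universal multiple of $\delta/r$, plus $O(1)$. So for a universal $\delta$ and small $r$, the opened pairs are steep on $O$, and they form a deformation.

We have obtained orthonormal framings $\tau_0,\dots,\tau_J$ joining the two ends, with $J\le N_0N(\delta)$. After opening, $\tau_{j-1}$ and $\tau_j$ are related by a deformation supported in a set $O_j$.

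\emph{Keeping the fields ample.} Write $\tau[\omega]$ for the pair of $\tau$ rotated by a function $\omega$. Two pivots rotate an orthogonal pair by any function of absolute value less than $\pi/2$. So fifty pivots add or subtract a function $\omega$ with values in $[0,12\pi]$, and they use only fields obtained by adding or subtracting multiples $s\omega$ with $s\in[0,1]$.

Put $\omega_0=0$. Suppose that we have reached $\tau_j[\omega_j]$ and that its negative field is $5$-ample on $M$. Let $\omega_{j+1}$ be given by Lemma \ref{lem:spin}, for the set $O_{j+1}$ and the negative fields of $\tau_j[s\omega_j]$, $s\in[0,1]$. Pivot along
\[
\tau_j[\omega_j]\longrightarrow\tau_j[\omega_j+\omega_{j+1}]\longrightarrow\tau_j[\omega_{j+1}].
\]
The negative fields are $4$-ample along the first arrow by part (2) of that lemma, and $5$-ample along the second by part (1). So the positive fields are $3$-ample.

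Since $\omega_{j+1}$ vanishes near $O_{j+1}$, we can now open the pair by two pivots, deform it, and close it by two pivots. Throughout, both fields are $4$-ample on $M\setminus O_{j+1}$, which every orbit meets. We arrive at $\tau_{j+1}[\omega_{j+1}]$, and its negative field is $5$-ample.

At the end, pivot in the same way from $\tau_J[\omega_J]$ to $\tau_J[\omega_{J+1}]$, taking $O_{J+1}=\emptyset$. The negative field of $\tau_J$ is $5$-ample. So part (2) of Lemma \ref{lem:spin} allows us to remove $\omega_{J+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The lower bound and the finiteness of $\dF$ are in Lemma \ref{lem:framed}. Let $\phi$ and $\psi$ be Anosov flows on $M$ and $M'$, and put $m=\dF(\tau_\phi,\tau_\psi)$.

Choose a steep orthogonal pair for $\phi$, and rotate it by a function from Lemma \ref{lem:spin}. This takes fifty pivots through nearly Anosov fields and ends at a pair whose negative field is $5$-ample. Do the same for $\psi$. If $m=0$, Proposition \ref{prop:short} joins the two resulting pairs.

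If $m>0$, Lemma \ref{lem:framed}(1) gives a framing $(X,Z)$ of $M$ in the class $\tau_\phi$ and $m$ disjoint annuli whose framed surgeries produce $\tau_\psi$. Near each annulus,
\[
Q=dh\,dk+t\,(dh^2+dk^2)
\]
is a Lyapunov form, where $t$ is the flow coordinate. Its null pair is steep, for a suitable metric, on a flow box containing the annulus in its interior. The annulus is adapted to this pair. Let $O$ be the union of these boxes.

Since $dk(Z)>0$, we can homotope $Z$ into the cone of the pair, keeping this inequality. Extend the pair to $M$ so that its cone contains $Z$. By Lemma \ref{lem:spin}, rotate it outside $O$ so that its negative field is $5$-ample on $M\setminus O$. After concentrating the twists to make them sharp, one surgery move takes this pair to a pair representing $\tau_\psi$. Both negative fields are $5$-ample. Proposition \ref{prop:short} joins these two pairs to the ones obtained from $\phi$ and $\psi$.

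In both cases we have a chain of universally bounded length from $\phi$ to $\psi$ whose surgery moves use $m$ annuli. Part (1) follows from Proposition \ref{prop:realize}.

For part (2), represent the given framing by a pair, make it ample by Lemma \ref{lem:spin}, and perturb it to be steep on a small ball. Apply Lemma \ref{lem:gates} to both fields outside that ball. By Lemmas \ref{lem:control} and \ref{lem:dodge}, both remain controllable off the gates. Lemma \ref{lem:necklace} then gives a system with two annuli. Its flow is Anosov, and by Lemma \ref{lem:twist} its framing is obtained from the given one by two framed surgeries. \qed

\subsection{Deriving the corollaries}
Corollary \ref{cor:same} is the case $\dF=0$ of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:cfg}]
By Theorem \ref{thm:main}, two transitive flows are joined by a finite path of transitive flows. By Theorem \ref{thm:tsang}, each edge of this path is an almost equivalence.
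\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trans}]
Let $(\eta^-,\eta^+)$ be a steep pair for $\phi$. Apply Lemma \ref{lem:gates} to $\eta^+$ outside a small ball, to get a field $\theta^+$ whose gates are crossed over their shadows by every half-orbit. By Lemmas \ref{lem:control}, \ref{lem:dodge} and \ref{lem:necklace}, $\eta^-$ has a necklace through these gates. The annulus forms a system with $(\eta^-,\theta^+)$, so its flow is transitive by Lemma \ref{lem:transitive}. It also forms a system without jumps with $(\eta^-,\eta^+)$, so its flow is a horizontal Goodman surgery on $\phi$.
\end{proof}

Almost equivalence preserves transitivity. So Corollary \ref{cor:trans}, applied to a non-transitive flow such as that of Franks and Williams \cite{FW80}, proves \cite[Conjecture 7.2]{Tsa24a}.

\section{Discussion and further questions}\label{sec:questions}

\subsection{Counting closed orbits}
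Theorem \ref{thm:tsang} does not bound the number of closed orbits needed to realize a horizontal surgery. So Theorem \ref{thm:main} gives no upper bound on distances in the graph considered in \cite{DS26}.

\begin{quest}
Is that distance bounded in terms of $\dF$? By Theorem \ref{thm:main}, this is equivalent to asking whether one horizontal Goodman surgery on a transitive flow can always be realized using a uniformly bounded number of closed orbits.
\end{quest}

\subsection{The constant, and singular flows}
We have made no attempt to optimize $C$. Our proof also uses a global framing throughout.

\begin{quest}
What is the smallest constant in Corollary \ref{cor:same}? Does Theorem \ref{thm:main} extend to pseudo-Anosov flows, with framings replaced by line fields on the normal bundle that have prescribed singularities?
\end{quest}

\begin{thebibliography}{Tsa24b}

\bibitem[BM25]{BM25} J.~Bowden and T.~Massoni, \emph{Topological invariance of Liouville structures for taut foliations and Anosov flows}, arXiv:2510.15325.

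\bibitem[BST26]{BST26} T.~Barthelm\'e, F.~Salmoiraghi and C.~C.~Tsang, \emph{There is only one transitive Anosov flow (in dimension 3, with orientable foliations, up to bicontact padding and Goodman surgeries)}, arXiv:2611.00977.

\bibitem[DGS04]{DGS04} F.~Ding, H.~Geiges and A.~Stipsicz, \emph{Surgery diagrams for contact 3-manifolds}, Turkish J. Math. 28 (2004), 41--74.

\bibitem[DS26]{DS26} P.~Dehornoy and M.~Shannon, \emph{Almost equivalence of suspension Anosov flows}, arXiv:1910.08457, version of July 2026.

\bibitem[EKO22]{EKO22} J.~Etnyre, M.~Kegel and S.~Onaran, \emph{Contact surgery numbers}, arXiv:2201.00157.

\bibitem[ET98]{ET98} Y.~Eliashberg and W.~Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem[Fri83]{Fri83} D.~Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983), 299--303.

\bibitem[FW80]{FW80} J.~Franks and R.~Williams, \emph{Anomalous Anosov flows}, Lecture Notes in Math. 819, Springer, 1980, 158--174.

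\bibitem[Goo83]{Goo83} S.~Goodman, \emph{Dehn surgery on Anosov flows}, Lecture Notes in Math. 1007, Springer, 1983, 300--307.

\bibitem[Gro86]{Gro86} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Hoz24]{Hoz24} S.~Hozoori, \emph{Symplectic geometry of Anosov flows in dimension three and bi-contact topology}, arXiv:2009.02768.

\bibitem[HT80]{HT80} M.~Handel and W.~Thurston, \emph{Anosov flows on new three manifolds}, Invent. Math. 59 (1980), 95--103.

\bibitem[Kap79]{Kap79} S.~Kaplan, \emph{Constructing framed 4-manifolds with given almost framed boundaries}, Trans. Amer. Math. Soc. 254 (1979), 237--263.

\bibitem[KNY25]{KNY25} M.~Kegel, I.~Nonino and M.~Yadav, \emph{Contact surgery distance}, arXiv:2512.14904.

\bibitem[Lew80]{Lew80} J.~Lewowicz, \emph{Lyapunov functions and topological stability}, J. Differential Equations 38 (1980), 192--209.

\bibitem[Mit95]{Mit95} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995), 1407--1421.

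\bibitem[NR13]{NR13} A.~Nabutovsky and R.~Rotman, \emph{Length of geodesics and quantitative Morse theory on loop spaces}, Geom. Funct. Anal. 23 (2013), 367--414.

\bibitem[Sal22]{Sal22} F.~Salmoiraghi, \emph{Goodman surgery and projectively Anosov flows}, arXiv:2202.01328.

\bibitem[Tsa24a]{Tsa24a} C.~C.~Tsang, \emph{Horizontal Goodman surgery and almost equivalence of pseudo-Anosov flows}, arXiv:2401.01847.

\bibitem[Tsa24b]{Tsa24b} C.~C.~Tsang, \emph{Examples of Anosov flows with genus one Birkhoff sections}, arXiv:2402.00229.

\bibitem[Tsa26]{Tsa26} C.~C.~Tsang, \emph{From pseudo-Anosov flows on graph manifolds to totally periodic flows}, arXiv:2603.27362.

\bibitem[Woj00]{Woj00} M.~Wojtkowski, \emph{Magnetic flows and Gaussian thermostats on manifolds of negative curvature}, Fund. Math. 163 (2000), 177--191.

\end{thebibliography}

\end{document}
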